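\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[top=29mm,bottom=29mm,left=33mm,right=33mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\RHom}{\mathbf{R}\!\Hom}
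\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\simto}{\xrightarrow{\ \sim\ }}

\begin{document}

\title[Derived equivalences of NCCRs in GIT]{Derived equivalences of noncommutative crepant resolutions in geometric invariant theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a generic representation of a reductive group $G$ with Gorenstein quotient $X/\!\!/G$. Assume that $X$ is self-dual, or more generally the sum of a self-dual representation and a quasi-symmetric sum of characters. We prove that all noncommutative crepant resolutions (NCCRs) of $X/\!\!/G$ given by modules of covariants are derived equivalent. More precisely, if $M$ and $N$ give two of them, then $\Hom(M,N)$ is a tilting module. This establishes Van den Bergh's conjecture for these NCCRs. The group need not be abelian or connected, the NCCRs may be twisted, and the theorem extends to nonlinear actions. As an application, for connected $G$, a representation that defines a tilting bundle on one generic GIT quotient stack of $X$ defines one on all of them. For arbitrary NCCRs of an arbitrary normal Gorenstein domain, we show that $\Hom(M,N)$ is tilting as soon as its depth is locally greater than half the dimension, and that this bound is sharp.
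\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
Crepant resolutions of a singularity are rarely unique, but Bondal and Orlov predicted that their derived categories are \cite{BO}. When Van den Bergh introduced noncommutative crepant resolutions (= NCCRs), he extended this prediction to them.

\begin{conj}[{\cite[Conjecture 4.6]{VdB04}}]\label{conj}
All crepant resolutions of a normal Gorenstein domain, commutative and noncommutative, are derived equivalent.
\end{conj}

Any two NCCRs are known to be derived equivalent in dimension at most three \cite{IR,IW13}. In higher dimensions, one of the main sources of NCCRs is invariant theory. \v{S}penko and Van den Bergh constructed NCCRs for quotients of quasi-symmetric representations of reductive groups, using the irreducible representations whose highest weights lie in a translate of a certain polytope \cite{SVdB17}. Halpern-Leistner and Sam related the resulting categories, called \emph{magic windows}, to GIT quotient stacks \cite{HLS}. Hara and Hirano showed that the equivalences between magic windows are induced by tilting modules, and described these modules by exchanges and mutations \cite{HH}.

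These results compare NCCRs that come from one particular construction. Invariant theory provides others, already for the multiplicative group (Example \ref{exa:nonmagic}). For weakly symmetric representations of tori, \v{S}penko and Van den Bergh proved that all NCCRs given by sums of characters are derived equivalent \cite{SVdB22}. Tomonaga classified such NCCRs, and connected them by mutations, when the class group has rank one \cite{Tom}. Both works rely on toric combinatorics.

The purpose of this paper is to treat reductive groups that need not be abelian. We do not classify the NCCRs. Instead, we show that the natural bimodule between any two of them is always tilting.

\subsection{The bimodule between two NCCRs}
Let $R$ be a normal Gorenstein domain. A nonzero reflexive $R$-module $M$ is \emph{modifying} if $\End_R(M)$ is a maximal Cohen--Macaulay $R$-module. It \emph{gives an NCCR} if, in addition, $\End_R(M)$ has finite global dimension. If $M$ and $N$ both give NCCRs, there is an obvious candidate for an equivalence, namely
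\begin{equation}\label{eq:functor}
\RHom(T,-)\colon \Db(\fmod\End_R(M))\to\Db(\fmod\End_R(N)),\qquad T:=\Hom_R(M,N).
\end{equation}
It is an equivalence when $T$ is a tilting module. Iyama and Wemyss gave a sufficient condition for this \cite{IW13}. It asks that the $i$-th term $M_i$ of an $(\add M)$-resolution of $N$ satisfy $\depth\Hom_R(M_i,N)\geq\dim R-i-1$, together with the dual condition. This is automatic in dimension three. In dimension four, $T$ can fail to be tilting even when $N$ is a mutation of $M$ (Example \ref{exa:sharp}).

\subsection{Modules of covariants}\label{sec:intro cov}
Let $X$ be a representation of a reductive group $G$, and put $S:=\Bbbk[X]$ and $R:=S^G$. Each representation $V$ of $G$ has a \emph{module of covariants}
\[
M(V):=(V\otimes S)^G.
\]
Following \cite{SVdB17}, we call $X$ \emph{generic} if the points with closed orbit and trivial stabilizer form a nonempty open set whose complement has codimension at least two. In this case $M(V)$ is reflexive, and $\Hom_R(M(U),M(U'))=M(\Hom(U,U'))$.

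When $G$ is connected, we call $X$ \emph{nearly self-dual} if
\[
X\cong X_0\oplus\chi_1\oplus\cdots\oplus\chi_n,
\]
where $X_0\cong X_0^*$, and the $\chi_i$ are characters of $G$ such that those on any given line sum to zero. The definition for disconnected groups is Definition \ref{dfn:nsd}. This class contains all quasi-symmetric representations of tori and all self-dual representations of reductive groups. The latter include symplectic and orthogonal representations and the representation spaces of symmetric quivers. Among their quotients are the varieties of square, symmetric or skew-symmetric matrices of bounded rank, and the spectra of trace rings and of rings of $\mathrm{SL}_2$-invariants.

\subsection{Main results}
The main theorem proves Conjecture \ref{conj} for all NCCRs given by modules of covariants of these representations.

\begin{thm}[\ref{thm:linear}, \ref{thm:global}]\label{intro:main}
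Let $X$ be a generic nearly self-dual representation of a reductive group $G$ such that $R$ is Gorenstein. Let $U$ and $U'$ be nonzero representations of $G$, and assume that $M(U)$ gives an NCCR $\Lambda$. Put $T:=\Hom_R(M(U),M(U'))$.
\begin{itemize}
\item[(1)] If $M(U')$ is modifying, then $\Ext^i_\Lambda(T,T)=0$ for all $i>0$.
\item[(2)] If $M(U')$ gives an NCCR, then $T$ is a tilting $\Lambda$-module. In particular, the two NCCRs are derived equivalent by \eqref{eq:functor}.
\end{itemize}
The same holds for twisted NCCRs, and for good quotients of smooth $G$-varieties whose slice representations are nearly self-dual.
\end{thm}

No condition is imposed on the highest weights of $U$ and $U'$. The theorem also needs no commutative or stacky crepant resolution. For instance, it applies to semisimple groups, which have no characters with which to vary the GIT quotient. When generic characters do exist, it has the following geometric consequence.

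\begin{thm}[\ref{thm:git}]\label{intro:git}
Assume in addition that $G$ is connected and has a generic character. For a representation $U$ of $G$, the following are equivalent.
\begin{itemize}
\item[(a)] $M(U)$ gives an NCCR of $R$.
\item[(b)] $U\otimes\cO$ is a tilting bundle on $[X^{\rm ss}(\ell)/G]$ for some generic character $\ell$.
\item[(c)] $U\otimes\cO$ is a tilting bundle on $[X^{\rm ss}(\ell)/G]$ for every generic character $\ell$.
\end{itemize}
\end{thm}

Thus magic windows are not exceptional in being valid for all chambers at once. The same is true of every window generated by representations of $G$. For tori, the derived equivalences between the NCCRs and the quotient stacks in these two theorems are due to \cite{SVdB22}.

The starting point of the proof is a criterion that involves no group.

\begin{thm}[\ref{thm:depth}]\label{intro:depth}
Let $M$ and $N$ give NCCRs of a normal Gorenstein domain $R$. If
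\[
\depth\Hom_R(M,N)_\p>\tfrac12\hgt\p
\]
for every prime ideal $\p$ of height at least four, then $\Hom_R(M,N)$ is a tilting $\End_R(M)$-module. This is false if $>$ is replaced by $\geq$.
\end{thm}

Theorem \ref{intro:main} follows from a graded refinement of the same idea. Let $d=\dim R$. By Luna's slice theorem and induction, the groups $\Ext^i_\Lambda(T,T)$ with $i>0$ have finite length. They are then controlled by the local cohomology of $S$ along the nullcone, and there is a perfect pairing between the groups in degrees $i$ and $d-i$. An estimate for the local cohomology shows that two classes can pair nontrivially only if their degrees add up to at least $d+\rank G$. Hence the groups vanish.

We do not prove Conjecture \ref{conj} in full. Theorem \ref{intro:main} concerns modules of covariants only. It also omits those quasi-symmetric representations of nonabelian groups that are not nearly self-dual, such as multiples of $V\oplus\Sym^2V^*$ for $\mathrm{SL}(V)$ with $\dim V=3$.

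\subsection{Notation}
Commutative rings are noetherian of finite Krull dimension. Modules over noncommutative rings are right modules, and CM means maximal Cohen--Macaulay. Groups and varieties are defined over an algebraically closed field $\Bbbk$ of characteristic zero, and representations are finite dimensional. A reductive group $G$ may be disconnected. We write $G^\circ$ for its identity component, $\g$ for its Lie algebra, and $\rank G$ for the dimension of a maximal torus. Weights are taken with respect to a fixed maximal torus. For a graded module $K$, the shift is defined by $K(v)_u=K_{u+v}$.

\section{Tilting bimodules between NCCRs}

\subsection{Noncommutative crepant resolutions}
This section sets up the algebra in a form that includes twisted NCCRs. Throughout, $R$ is a normal Gorenstein domain.

A \emph{reflexive Azumaya algebra} is a nonzero $R$-algebra $A$ that is finitely generated and reflexive as an $R$-module, and such that $A_\p$ is an Azumaya $R_\p$-algebra whenever $\hgt\p\leq1$. It is a \emph{twisted NCCR} if it is CM over $R$ and has finite global dimension \cite[Section 3]{SVdB17}. An NCCR is a twisted NCCR of the form $\End_R(M)$ with $M$ reflexive.

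\begin{dfn}
A \emph{Morita triple} over $R$ is a triple
\[
(\Lambda,\Gamma,T)=(eAe,\ fAf,\ fAe),
\]
where $A$ is a reflexive Azumaya algebra and $e,f\in A$ are nonzero idempotents with $e+f=1$. Its \emph{opposite} is the Morita triple $(\Gamma^{\op},\Lambda^{\op},T)$ obtained from $A^{\op}$.
\end{dfn}

For nonzero reflexive modules $M$ and $N$, the algebra $A=\End_R(M\oplus N)$ gives the Morita triple $(\End_R(M),\End_R(N),\Hom_R(M,N))$. The next lemma is standard (cf.\ \cite{IR,IW14}).

\begin{lem}\label{lem:basic}
Let $(\Lambda,\Gamma,T)$ be a Morita triple.
\begin{itemize}
\item[(1)] The natural map $\Gamma\to\End_\Lambda(T)$ is an isomorphism.
\item[(2)] If $\Lambda$ is CM, then $\RHom_\Lambda(K,\Lambda)\cong\RHom_R(K,R)$ as complexes of $\Lambda^{\op}$-modules, for every $K\in\fmod\Lambda$.
\item[(3)] If $R$ is local and $\Lambda$ is a twisted NCCR, then $\pd_\Lambda K=\dim R-\depth_RK$ for every nonzero $K\in\fmod\Lambda$.
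\end{itemize}
\end{lem}

\begin{proof}
Let $\hgt\p\leq1$. A nonzero idempotent of the Azumaya algebra $A_\p$ generates the unit ideal. Hence $\Lambda_\p$ is Azumaya, and $T_\p$ is a progenerator with endomorphism ring $\Gamma_\p$. The map in (1) is therefore a map of reflexive modules that is bijective in codimension one, so it is bijective. By the same reasoning, the reduced trace form gives a bimodule isomorphism $\Lambda\cong\Hom_R(\Lambda,R)$.

If $\Lambda$ is CM, this reads $\Lambda\cong\RHom_R(\Lambda,R)$, and (2) follows by adjunction.

In (3), $\pd_\Lambda K$ is finite, so it is the largest $i$ with $\Ext^i_\Lambda(K,\Lambda)\neq0$. By (2) and local duality, this number is $\dim R-\depth_RK$.
\end{proof}

A module $T\in\fmod\Lambda$ is \emph{tilting} if it has finite projective dimension, $\Ext^{i}_\Lambda(T,T)=0$ for $i>0$, and there is an exact sequence $0\to\Lambda\to T^0\to\cdots\to T^n\to0$ with all $T^j\in\add T$. In this case $\RHom_\Lambda(T,-)$ is an equivalence from $\Db(\fmod\Lambda)$ to $\Db(\fmod\End_\Lambda(T))$ \cite{Hap,Ric}.

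\begin{lem}\label{lem:two sided}
Let $(\Lambda,\Gamma,T)$ be a Morita triple in which $\Lambda$ and $\Gamma$ are twisted NCCRs. If $\Ext^i_\Lambda(T,T)=0$ and $\Ext^i_{\Gamma^{\op}}(T,T)=0$ for all $i>0$, then $T$ is a tilting $\Lambda$-module with endomorphism ring $\Gamma$.
\end{lem}

\begin{proof}
Take a finite resolution of $T$ by finitely generated projective $\Gamma^{\op}$-modules, and apply $\Hom_{\Gamma^{\op}}(-,T)$. By the second vanishing and Lemma \ref{lem:basic}\,(1) for the opposite triple, the result is an exact sequence $0\to\Lambda\to T^0\to\cdots\to T^n\to0$ with $T^j\in\add T$. The other two conditions hold by assumption.
\end{proof}

\subsection{Self-extensions and local cohomology}
In this section, $(\Lambda,\Gamma,T)$ is a Morita triple such that $\Lambda$ is a twisted NCCR and $\Gamma$ is CM. Put
\[
\cA:=\RHom_\Lambda(T,T)\in\Db(\fmod R),\qquad E^i:=H^i(\cA)=\Ext^i_\Lambda(T,T).
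\]

\begin{lem}\label{lem:local}
Let $\m$ be a maximal ideal of height $d$, and assume that $E^i$ is supported at $\m$ for all $i>0$. If $i>0$ and $E^i\neq0$, then $i\leq d-2$ and the natural map
$H^i_\m(\cA)\to E^i$
is an isomorphism.
\end{lem}

\begin{proof}
The module $T$ is reflexive, so $\depth T_\m\geq\min\{2,d\}$. By Lemma \ref{lem:basic}\,(3), its projective dimension over $\Lambda_\m$ is at most $\max\{0,d-2\}$. Thus $i\leq d-2$.

Lemma \ref{lem:basic}\,(1) gives an exact triangle $\Gamma\to\cA\to\tau_{>0}\cA\to\Gamma[1]$. The cohomology of the third term is supported at $\m$, so there is an exact sequence
\[
H^i_\m(\Gamma)\to H^i_\m(\cA)\to E^i\to H^{i+1}_\m(\Gamma).
\]
The outer terms vanish because $\Gamma$ is CM and $i+1<d$.
\end{proof}

\begin{lem}\label{lem:selfdual}
There is an isomorphism $\RHom_R(\cA,R)\cong\cA$. If $R$ and $A$ are $\bZ^q$-graded and $e$ has degree zero, it is an isomorphism of complexes of graded modules.
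\end{lem}

\begin{proof}
Write $T^\dagger:=\RHom_R(T,R)$. Since $T$ is perfect over $\Lambda$, Lemma \ref{lem:basic}\,(2) gives
\[
\cA\cong T\otimes^{\mathbf L}_\Lambda\RHom_\Lambda(T,\Lambda)\cong T\otimes_\Lambda^{\mathbf L}T^\dagger.
\]
By adjunction and Gorenstein biduality,
\[
\RHom_R(\cA,R)\cong\RHom_\Lambda(T,\RHom_R(T^\dagger,R))\cong\RHom_\Lambda(T,T).
\]
In the graded case all these maps have degree zero, because the reduced trace does.
\end{proof}

\subsection{A depth criterion}
The following proof localizes at a minimal bad prime, as in \cite{IW13}.

\begin{thm}\label{thm:depth}
Let $(\Lambda,\Gamma,T)$ be a Morita triple such that $\Lambda$ is a twisted NCCR and $\Gamma$ is CM. Assume that $2\depth T_\p>\hgt\p$ for every prime $\p$ of height at least four. Then $\Ext^i_\Lambda(T,T)=0$ for all $i>0$. If $\Gamma$ is also a twisted NCCR, then $T$ is a tilting $\Lambda$-module with endomorphism ring $\Gamma$.
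\end{thm}

\begin{proof}
Suppose that $\bigoplus_{i>0}E^i\neq0$, and localize at a minimal prime of its support. Then $(R,\m)$ is local of some dimension $d$, and Lemma \ref{lem:local} applies. Choose $i>0$ with $E^i\neq0$, and put $t:=\depth T$. The lemma gives $d\geq3$. We have $2t>d$, by assumption if $d\geq4$ and by reflexivity if $d=3$.

Lemma \ref{lem:basic}\,(3) shows that $i\leq d-t$. On the other hand,
\[
\mathbf R\Gamma_\m(\cA)\cong\RHom_\Lambda(T,\mathbf R\Gamma_\m(T))
\]
has no cohomology in degrees less than $t$. Lemma \ref{lem:local} therefore gives $i\geq t$. Hence $2t\leq d$, a contradiction.

For the last assertion, apply the first one to the opposite triple and use Lemma \ref{lem:two sided}.
\end{proof}

The strict inequality is needed.

\begin{exa}\label{exa:sharp}
Let $R$ and $L$ be the even and odd parts of $\Bbbk[[x_1,\dots,x_4]]$, and let $\m$ be the maximal ideal of $R$. The module $M:=R\oplus L$ gives an NCCR $\Lambda$, the skew group ring of $\{\pm1\}$. The odd part of the Koszul complex of $x_1,\dots,x_4$ is an exact sequence
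\[
0\to L\xrightarrow{\ \iota\ }R^4\to L^6\to R^4\to L\to0.
\]
Let $K$ be the kernel of the map $R^4\to L$. Then $N:=R\oplus K$ is the right mutation of $M$ at $R$, so it gives an NCCR \cite[Theorem 6.10]{IW14}.

Applying $\Hom_R(M,-)$ to the sequence recovers the whole Koszul complex. Thus $P:=\Hom_R(M,K)$ has the projective resolution
\[
0\to\Hom_R(M,L)\to\Hom_R(M,R^4)\to\Hom_R(M,L^6)\to P\to0,
\]
and $\Ext^2_\Lambda(P,P)$ is the cokernel of $\iota^*\colon\Hom_R(R^4,K)\to\Hom_R(L,K)$. Every map in the image of $\iota^*$ takes values in $\m K$, since $\iota(L)\subset\m R^4$. As $L^6\to K$ is surjective, some map $L\to K$ does not. Hence $\Ext^2_\Lambda(P,P)\neq0$.

So $T=\Hom_R(M,N)$ is not tilting. Its projective dimension is two, and therefore $\depth T=2=\frac12\dim R$.
\end{exa}

\section{Nearly self-dual representations and GIT quotients}

\subsection{Nearly self-dual representations}\label{sec:nsd}
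Let $G$ be a reductive group. A representation is \emph{quasi-symmetric} if, for every line through the origin of the real weight space, the weights on that line sum to zero when counted with multiplicity \cite{SVdB17}. We say that a character of $G^\circ$ is \emph{invariant} if it is fixed under conjugation by $G$.

\begin{dfn}\label{dfn:nsd}
A representation $X$ of $G$ is \emph{nearly self-dual} if it is quasi-symmetric and the class $[X]-[X^*]$ in the representation ring of $G^\circ$ is an integral combination of invariant characters.
\end{dfn}

Self-dual representations are nearly self-dual. For connected groups, Lemma \ref{lem:decomposition} shows that this definition agrees with the one in Section \ref{sec:intro cov}.

\begin{lem}\label{lem:restriction}
Let $X$ be a nearly self-dual representation of $G$, and let $H\subset G$ be a closed reductive subgroup with Lie algebra $\h$. If $X|_H\cong X'\oplus\g/\h$, then $X'$ is a nearly self-dual representation of $H$.
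\end{lem}

\begin{proof}
We may assume that the maximal torus of $H$ lies in that of $G$. Under restriction, a line of weights maps to a line or to zero, so $X|_H$ is quasi-symmetric. Invariant characters of $G^\circ$ restrict to invariant characters of $H^\circ$. Hence $X|_H$ is nearly self-dual.

Both $\g$ and $\h$ are self-dual over $H^\circ$, and so is $\g/\h$. Removing a summand that is self-dual over $H^\circ$ affects neither condition of the definition.
\end{proof}

\begin{lem}\label{lem:decomposition}
A nearly self-dual representation has a decomposition into $G$-stable subspaces
\begin{equation}\label{eq:decomposition}
X=X_0\oplus X_1\oplus\cdots\oplus X_s,\qquad X_j=X_j^+\oplus X_j^-\quad(1\leq j\leq s),
\end{equation}
with the following properties. The summand $X_0$ is self-dual over $G^\circ$. Each $X_j^\pm$ is nonzero and is a sum of nontrivial characters of $G^\circ$. The weights of $X_j^+$ lie on one open ray, and those of $X_j^-$ on the opposite ray.
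\end{lem}

\begin{proof}
For a nontrivial invariant character $\chi$, let $X_\chi$ be the corresponding $G^\circ$-isotypic component. Let $X_0$ be the sum of all other isotypic components. These subspaces are $G$-stable, and $X_0$ is self-dual over $G^\circ$ by the definition. Since $X$ and $X_0$ are quasi-symmetric, so is $\bigoplus_\chi X_\chi$. Thus a line that contains a weight of $\bigoplus_\chi X_\chi$ contains one on each of its two rays. It remains to collect the $X_\chi$ according to their rays.
\end{proof}

\subsection{Local cohomology of modules of covariants}\label{sec:lc}
Fix a nearly self-dual representation $X$ and a decomposition \eqref{eq:decomposition}. Put $S:=\Bbbk[X]$ and $R:=S^G$. We study the local cohomology of modules of covariants through the nullcone, as in \cite{VdB91}.

The degrees in the coordinates of $X_0,X_1^+,X_1^-,\dots,X_s^+,X_s^-$ define an $\bN^{2s+1}$-grading on $S$ that is preserved by $G$. We write degrees as $u=(u_0,u_1^+,u_1^-,\dots,u_s^+,u_s^-)$, and put
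\[
a_j^\pm:=\dim X_j^\pm,\qquad a:=(\dim X_0,a_1^+,a_1^-,\dots,a_s^+,a_s^-).
\]
The ring $R$ and all modules of covariants are $\bN^{2s+1}$-graded. Let $\m\subset R$ be the graded maximal ideal.

For $0\leq j\leq s$, let $\cN_j\subset X_j$ be the nullcone, that is, the common zero set of the homogeneous invariants of positive degree on $X_j$. It is the same for $G$ and for $G^\circ$. Let $c$ be the codimension of $\cN_0$ in $X_0$. The first estimate below is of the kind known as virtual smallness for symmetric quivers \cite{MR}.

\begin{lem}\label{lem:nullcone}
The following hold.
\begin{itemize}
\item[(1)] $2c\geq\dim X_0-\dim G+\rank G$.
\item[(2)] $\cN_j=X_j^+\cup X_j^-$ for $1\leq j\leq s$.
\end{itemize}
\end{lem}

\begin{proof}
(1) For a one-parameter subgroup $\lambda$ of the maximal torus, let $X_0^{\lambda>0}$ be the sum of the positive weight spaces of $\lambda$. There are finitely many such subspaces. By the Hilbert--Mumford criterion, $\cN_0$ is the union of the sets $G^\circ\cdot X_0^{\lambda>0}$.

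Each $X_0^{\lambda>0}$ is stable under a Borel subgroup $B$ of $G^\circ$. By self-duality, its dimension is at most $\frac12\dim X_0$. Hence
\[
\dim\cN_0\leq\dim G^\circ/B+\tfrac12\dim X_0=\tfrac12(\dim G-\rank G+\dim X_0).
\]

(2) A one-parameter subgroup that is positive on the weights of $X_j^+$ contracts $X_j^+$ to the origin, and its inverse contracts $X_j^-$. So both subspaces lie in $\cN_j$.

Conversely, let $x\notin X_j^+\cup X_j^-$. There are linear forms $y^\pm$ on $X_j^\pm$ that are $G^\circ$-eigenvectors and do not vanish at $x$. Their characters lie on opposite rays. Thus $(y^+)^p(y^-)^q$ is $G^\circ$-invariant for some $p,q>0$, and $x\notin\cN_j$.
\end{proof}

\begin{dfn}\label{dfn:omega}
Let $\Omega\subset\bZ\times\bZ^{2s+1}$ be the set of pairs $(i,u)$ for which there are signs $\varepsilon_1,\dots,\varepsilon_s\in\{+,-\}$ such that
\[
u_j^{\varepsilon_j}\leq-a_j^{\varepsilon_j}\quad(1\leq j\leq s)
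\qquad\text{and}\qquad
i\geq c+\sum_{j=1}^s a_j^{\varepsilon_j}.
\]
\end{dfn}

It is clear from the definition that
\begin{equation}\label{eq:monotone}
(i,u+v)\in\Omega,\quad v\in\bN^{2s+1},\quad p\geq0\quad\Longrightarrow\quad(i+p,u)\in\Omega.
\end{equation}

\begin{prop}\label{prop:omega}
Let $V$ be a representation of $G$. If $H^i_\m(M(V))_u\neq0$, then $(i,u)\in\Omega$.
\end{prop}

\begin{proof}
For $0\leq j\leq s$, choose a finite sequence $\mathbf y_j$ of homogeneous generators of the graded maximal ideal of $\Bbbk[X_j]^G$. Put $\mathbf y:=(\mathbf y_0,\dots,\mathbf y_s)$. Choose also homogeneous generators $\mathbf z$ of $\m$. Write $\check C$ for the extended \v{C}ech complex. The local cohomology of $M(V)$ is computed by
\[
\check C(\mathbf y,\mathbf z;M(V))=\bigl(V\otimes\check C(\mathbf y,\mathbf z;S)\bigr)^G.
\]
Taking invariants is exact. So it suffices to show that the cohomology of $\check C(\mathbf y,\mathbf z;S)$ lies in bidegrees belonging to $\Omega$.

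We first treat $\check C(\mathbf y;S)$. By the K\"unneth formula, its cohomology is
\begin{equation}\label{eq:kunneth}
\bigotimes_{j=0}^sH^\bullet_{\cN_j}(\Bbbk[X_j]).
\end{equation}
Since $X_0$ is smooth, the factor with $j=0$ vanishes in cohomological degrees less than $c$. For $j\geq1$, Lemma \ref{lem:nullcone}\,(2) gives a Mayer--Vietoris sequence
\[
H^i_{X_j^-}(\Bbbk[X_j])\oplus H^i_{X_j^+}(\Bbbk[X_j])\to H^i_{\cN_j}(\Bbbk[X_j])\to H^{i+1}_{\{0\}}(\Bbbk[X_j]).
\]
The module $H^i_{X_j^{-\varepsilon}}(\Bbbk[X_j])$ is nonzero only for $i=a_j^\varepsilon$. It is spanned by Laurent monomials in which every coordinate of $X_j^\varepsilon$ has negative exponent. The last term is nonzero only for $i=a_j^++a_j^--1\geq a_j^+$, and there all exponents are negative.

Hence, if $H^i_{\cN_j}(\Bbbk[X_j])$ is nonzero in degree $(u_j^+,u_j^-)$, there is a sign $\varepsilon$ with $u_j^\varepsilon\leq-a_j^\varepsilon$ and $i\geq a_j^\varepsilon$. It follows that the bidegrees of \eqref{eq:kunneth} belong to $\Omega$.

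The complex $\check C(\mathbf y,\mathbf z;S)$ has a finite filtration whose factors have the form $\check C(\mathbf y;S)[1/z][-p]$, where $p\geq0$ and $z\in R$ is homogeneous. If such a factor has cohomology in bidegree $(i,u)$, then \eqref{eq:kunneth} is nonzero in bidegree $(i-p,u+n\deg z)$ for some $n\geq0$. Now \eqref{eq:monotone} gives $(i,u)\in\Omega$.
\end{proof}

\subsection{Generic actions and slices}\label{sec:generic}
This section collects the facts about quotients that are needed later.

Let $Z$ be a smooth connected $G$-variety with a good quotient $\pi\colon Z\to Y$. Let $Z^{\rm ts}$ be the open set of points with closed orbit and trivial stabilizer. We assume that the action is \emph{generic}, meaning that $Z^{\rm ts}$ is nonempty and its complement has codimension at least two. By Luna's slice theorem \cite{Luna}, $Z^{\rm ts}$ is the inverse image of a smooth open subset $Y^{\rm ts}\subset Y$, and it is a principal $G$-bundle over $Y^{\rm ts}$. The variety $Y$ is normal. The inverse image of a divisor in $Y$ contains a divisor, so $Y\setminus Y^{\rm ts}$ also has codimension at least two.

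To include twisted NCCRs, fix a reductive central extension $\widetilde G\to G$ and a character of its kernel. A \emph{twisted bundle} is a nonzero $\widetilde G$-equivariant vector bundle on $Z$ on which the kernel acts by this character. \emph{Twisted representations} are defined in the same way. The untwisted case is $\widetilde G=G$. Two twisted bundles $\cU$ and $\cU'$ define coherent sheaves on $Y$:
\begin{equation}\label{eq:triple}
\Lambda:=\bigl(\pi_*\mathcal End(\cU)\bigr)^G,\qquad
\Gamma:=\bigl(\pi_*\mathcal End(\cU')\bigr)^G,\qquad
T:=\bigl(\pi_*\mathcal Hom(\cU,\cU')\bigr)^G.
\end{equation}
The sheaf $(\pi_*\mathcal End(\cU\oplus\cU'))^G$ is Azumaya on $Y^{\rm ts}$ by descent. It is the direct image of its restriction to $Y^{\rm ts}$, so it is reflexive. Thus, if $Y$ is Gorenstein, \eqref{eq:triple} is a Morita triple over every affine open subset.

When $Z=X$ is a representation, and $\cU=U\otimes\cO_X$ and $\cU'=U'\otimes\cO_X$, this triple is
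\begin{equation}\label{eq:linear triple}
\Lambda=M(\End U),\qquad\Gamma=M(\End U'),\qquad T=M(\Hom(U,U')).
\end{equation}
In the untwisted case it is the Morita triple of the reflexive modules $M(U)$ and $M(U')$.

\begin{lem}[cf.\ \cite{Knop}]\label{lem:canonical}
In the setting of Section \ref{sec:lc}, assume that $X$ is generic and $R$ is Gorenstein. Then the graded canonical module of $R$ is $R(-a)$.
\end{lem}

\begin{proof}
The graded canonical module is the module of top differential forms on $Y^{\rm ts}$. On $X^{\rm ts}$ there is an isomorphism $\pi^*\omega_Y\cong\omega_X\otimes\det\g$, compatible with $G$ and with the grading. A constant volume form on $X$ has degree $a$. Hence $\omega_R\cong M(\kappa)(-a)$ for the character $\kappa=\det X^*\otimes\det\g$.

As $R$ is Gorenstein, $M(\kappa)$ is freely generated by one homogeneous element. This is a polynomial on $X$ with no zeros on $X^{\rm ts}$. By genericity it is constant, so it has degree zero.
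\end{proof}

Let $y\in Y$ be a closed point, and let $x$ lie on the closed orbit over $y$. The stabilizer $H:=G_x$ is reductive. Its \emph{slice representation} is $X_x:=T_xZ/T_x(G\cdot x)$, so that $T_xZ\cong X_x\oplus\g/\h$. The fibres of $\cU$ and $\cU'$ at $x$ are twisted representations of $H$. Let $(\Lambda_x,\Gamma_x,T_x)$ be the triple \eqref{eq:linear triple} that they define over $R_x:=\Bbbk[X_x]^H$.

\begin{lem}\label{lem:slice}
The representation $X_x$ of $H$ is generic. Each of the following properties holds for $(Y,\Lambda,\Gamma,T)$ at $y$ if and only if it holds for $(R_x,\Lambda_x,\Gamma_x,T_x)$:
\begin{itemize}
\item the base is Gorenstein;
\item $\Lambda$ is CM, or $\Gamma$ is CM;
\item $\Lambda$ has finite global dimension;
\item $\Ext^i_\Lambda(T,T)=0$ for all $i>0$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $Y$ is affine. Luna's theorem gives a smooth affine $H$-stable locally closed subvariety $W\subset Z$ through $x$, and strongly \'etale maps $G\times^HW\to Z$ and $W\to X_x$, the second sending $x$ to $0$. Strongly \'etale maps preserve stabilizers and closedness of orbits. Hence the complement of $X_x^{\rm ts}$ has codimension at least two near $0$. This complement is a cone, so $X_x$ is generic.

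By reductivity, the evaluation map from $H^0(W,\cU)$ to the fibre $U$ at $x$ has an equivariant section. It defines an equivariant map $U\otimes\cO_W\to\cU|_W$. This map becomes an isomorphism when $W$ is replaced by a suitable saturated neighbourhood of $x$. The same applies to $\cU'$. Therefore the completion of $(Y,\Lambda,\Gamma,T)$ at $y$ is isomorphic to the completion of $(R_x,\Lambda_x,\Gamma_x,T_x)$ at the origin.

Each listed property can be checked after completion. For the graded objects, each holds as soon as it holds at the origin; for the global dimension see \cite[Proposition 3.4]{SVdB17}.
\end{proof}

\section{Main results}

\subsection{Linear actions}
We now combine the duality of Lemma \ref{lem:selfdual} with the estimate of Proposition \ref{prop:omega}.

\begin{thm}\label{thm:linear}
Let $X$ be a generic nearly self-dual representation of a reductive group $G$ such that $R=\Bbbk[X]^G$ is Gorenstein. Let $U$ and $U'$ be twisted representations, and define $(\Lambda,\Gamma,T)$ by \eqref{eq:linear triple}. Assume that $\Lambda$ is a twisted NCCR.
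\begin{itemize}
\item[(1)] If $\Gamma$ is CM, then $\Ext^i_\Lambda(T,T)=0$ for all $i>0$.
\item[(2)] If $\Gamma$ is a twisted NCCR, then $T$ is a tilting $\Lambda$-module, and
\[
\RHom_\Lambda(T,-)\colon\Db(\fmod\Lambda)\simto\Db(\fmod\Gamma)
\]
is an $R$-linear equivalence.
\end{itemize}
\end{thm}

\begin{proof}
The opposite of $(\Lambda,\Gamma,T)$ is the triple attached to $(U'^*,U^*)$, for the inverse central character. So (2) follows from (1) and Lemma \ref{lem:two sided}.

We prove (1) by induction on $(\dim G,\ \#(G/G^\circ),\ \dim X)$ in the lexicographic order. As before, put $\cA:=\RHom_\Lambda(T,T)$ and $E^i:=H^i(\cA)$. If $G$ is finite, then every module of covariants is CM, so $T$ is projective by Lemma \ref{lem:basic}\,(3). Hence we may assume that $\rank G\geq1$.

\smallskip
\noindent\emph{Step 1: reduction to finite length.}
Suppose that $X^G\neq0$, and write $X=X^G\oplus X'$. The objects $R,\Lambda,\Gamma,T$ are obtained from those for $X'$ by adjoining polynomial variables. The hypotheses pass to $X'$ and the conclusion passes back, so the induction hypothesis applies.

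Thus we may assume that $X^G=0$. Let $y$ be a closed point of $\Spec R$ other than the origin, and let $x$ lie on the closed orbit over $y$. Then $x\neq0$, so $G_x$ is a proper subgroup of $G$. By Lemmas \ref{lem:restriction} and \ref{lem:slice}, the slice $X_x$ and the triple $(\Lambda_x,\Gamma_x,T_x)$ satisfy the hypotheses of (1). By induction and Lemma \ref{lem:slice}, the modules $E^i$ with $i>0$ vanish at $y$.

Hence these modules are supported at $\m$, and Lemma \ref{lem:local} applies with
\[
d=\dim R=\dim X-\dim G.
\]

\smallskip
\noindent\emph{Step 2: if $i>0$ and $E^i_u\neq0$, then $(i,u)\in\Omega$.}
We use the grading of Section \ref{sec:lc}. Both $\Lambda$ and $T$ are $\bN^{2s+1}$-graded. So $T$ has a graded free resolution $F_\bullet$, possibly infinite, in which each $F_p$ is a finite sum of modules $\Lambda(-v)$ with $v\in\bN^{2s+1}$.

Let $\mathbf z$ be homogeneous generators of $\m$. The local cohomology of $\cA$ is computed by the first quadrant double complex
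\[
\check C\bigl(\mathbf z;\Hom_\Lambda(F_\bullet,T)\bigr)=\Hom_\Lambda\bigl(F_\bullet,\check C(\mathbf z;T)\bigr).
\]
This gives a spectral sequence of graded vector spaces
\[
\Hom_\Lambda(F_p,H^q_\m(T))\Longrightarrow H^{p+q}_\m(\cA).
\]
By Lemma \ref{lem:local}, $H^i_\m(\cA)_u\neq0$. Hence $H^{i-p}_\m(T)_{u+v}\neq0$ for some $p\geq0$ and some $v\in\bN^{2s+1}$.

The space $\Hom(U,U')$ is a representation of $G$, so $T$ is a module of covariants. Proposition \ref{prop:omega} gives $(i-p,u+v)\in\Omega$, and then $(i,u)\in\Omega$ by \eqref{eq:monotone}.

\smallskip
\noindent\emph{Step 3: duality.}
Suppose that $E^i_u\neq0$ for some $i>0$ and some $u$. By Lemma \ref{lem:local}, graded local duality \cite{GW}, and Lemmas \ref{lem:canonical} and \ref{lem:selfdual},
\[
(E^i_u)^*\cong\bigl(H^i_\m(\cA)_u\bigr)^*\cong\Ext^{d-i}_R(\cA,R(-a))_{-u}\cong E^{d-i}_{-u-a}.
\]
Since $d-i\geq2$, Step 2 applies to both ends, and gives
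\[
(i,u)\in\Omega\qquad\text{and}\qquad(d-i,-u-a)\in\Omega.
\]
Let $(\varepsilon_j)$ and $(\varepsilon'_j)$ be signs for these two pairs as in Definition \ref{dfn:omega}. If $\varepsilon_j=\varepsilon'_j=\varepsilon$ for some $j$, then
\[
u_j^\varepsilon\leq-a_j^\varepsilon<0
\qquad\text{and}\qquad
-u_j^\varepsilon-a_j^\varepsilon\leq-a_j^\varepsilon.
\]
The second inequality says that $u_j^\varepsilon\geq0$, which is impossible. Thus $\varepsilon'_j=-\varepsilon_j$ for every $j$.

Adding the lower bounds for $i$ and $d-i$, and using Lemma \ref{lem:nullcone}\,(1), we obtain
\[
d=i+(d-i)\geq2c+\sum_{j=1}^s(a_j^++a_j^-)\geq\dim X-\dim G+\rank G=d+\rank G.
\]
This contradicts $\rank G\geq1$.
\end{proof}

Mutation preserves both the property of giving an NCCR and the derived category \cite[Theorems 6.8 and 6.10]{IW14}. Therefore the theorem has the following consequence.

\begin{cor}
For $X$ as in Theorem \ref{thm:linear}, consider all NCCRs of $R$ that are obtained by iterated Iyama--Wemyss mutations from NCCRs given by modules of covariants. Any two of them are derived equivalent.
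\end{cor}

\subsection{Smooth varieties with good quotients}
The equivalence in Theorem \ref{thm:linear} involves no choices, so it globalizes. A sheaf of algebras on a variety is called a twisted NCCR if it is one over each affine open subset.

\begin{thm}\label{thm:global}
Let $G$ act generically on a smooth connected variety $Z$ with a Gorenstein good quotient $Y$. Assume that the slice representation at each point with closed orbit is nearly self-dual. Let $\cU$ and $\cU'$ be twisted bundles such that the sheaves $\Lambda$ and $\Gamma$ in \eqref{eq:triple} are twisted NCCRs. Then
\[
\mathbf R\mathcal Hom_\Lambda(T,-)\colon\Db(\coh\Lambda)\simto\Db(\coh\Gamma)
\]
is an equivalence.
\end{thm}

\begin{proof}
By Lemma \ref{lem:slice} and Theorem \ref{thm:linear}\,(1), the sheaves $\mathcal Ext^i_\Lambda(T,T)$ vanish for $i>0$. The same argument for $(\cU'^*,\cU^*)$ gives the vanishing over $\Gamma^{\op}$. By Lemma \ref{lem:two sided}, $T$ is tilting over every affine open subset of $Y$.

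The functor has the left adjoint $-\otimes^{\mathbf L}_\Gamma T$. The unit and counit are isomorphisms over affine open subsets, and hence are isomorphisms.
\end{proof}

\begin{rem}
The hypothesis on slices holds for the usual GIT presentation of the moduli space of semistable vector bundles on a smooth projective curve. At a polystable bundle $\bigoplus_iV_i\otimes F_i$, the slice is $\bigoplus_{i,j}\Hom(V_i,V_j)\otimes\Ext^1(F_i,F_j)$. The stable bundles $F_i$ have equal slopes, so $\dim\Ext^1(F_i,F_j)$ is symmetric in $i$ and $j$ by Riemann--Roch. Hence the slice is self-dual.
\end{rem}

\section{Applications to GIT quotient stacks}

In this section $G$ is connected, $X$ is a generic nearly self-dual representation, and nothing is twisted. Then $\det X$ is trivial, so $R$ is Gorenstein \cite{Knop}.

Let $\beta_1,\dots,\beta_n$ be the weights of $X$. A character $\ell$ of $G$ is \emph{generic} if it is not parallel to any facet of the polytope $\sum_i[0,1]\beta_i$. For such $\ell$, put $\X_\ell:=[X^{\rm ss}(\ell)/G]$. We use two known facts, which hold for all generic quasi-symmetric representations.
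\begin{itemize}
\item[(F1)] The stack $\X_\ell$ is a smooth Deligne--Mumford stack. There is a representation $U_0$ of $G$, given by a magic window, such that $U_0\otimes\cO$ is a tilting bundle on $\X_\ell$. See \cite[Proposition 2.1 and Theorem 3.2]{HLS} and \cite[Section 4.1]{HH}.
\item[(F2)] The map $\X_\ell\to\Spec R$ is a stacky crepant resolution, and the endomorphism algebra of any tilting bundle on $\X_\ell$ is an NCCR of $R$. See \cite[Sections 2.3 and 4.2]{HH}.
\end{itemize}
By the Hilbert--Mumford criterion, $X^{\rm ts}\subset X^{\rm ss}(\ell)$. So the unstable locus has codimension at least two, and
\begin{equation}\label{eq:hom}
\Hom_{\X_\ell}(U\otimes\cO,U'\otimes\cO)=M(\Hom(U,U'))
\end{equation}
for all representations $U$ and $U'$.

\begin{thm}\label{thm:git}
Assume that $G$ has a generic character, and let $U$ be a nonzero representation of $G$.
\begin{itemize}
\item[(1)] If $M(U)$ is modifying, then $\Ext^i_{\X_\ell}(U\otimes\cO,U\otimes\cO)=0$ for all $i>0$ and all generic $\ell$.
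\item[(2)] The following are equivalent.
\begin{itemize}
\item[(a)] $M(U)$ gives an NCCR of $R$.
\item[(b)] $U\otimes\cO$ is a tilting bundle on $\X_\ell$ for some generic $\ell$.
\item[(c)] $U\otimes\cO$ is a tilting bundle on $\X_\ell$ for every generic $\ell$.
\end{itemize}
\end{itemize}
\end{thm}

\begin{proof}
Fix a generic $\ell$, and let $q\colon\X_\ell\to X^{\rm ss}(\ell)/\!\!/G$ be the quotient map. The functor $q_*$ is exact, and its target is projective over $\Spec R$. There is a character $L$ of $G$, a power of $\ell$, such that $L\otimes\cO$ is the pullback of an ample line bundle.

Let $U_0$ be as in (F1). For $m\geq0$, put $\cV:=U_0\otimes L^{-m}\otimes\cO$. This is a tilting bundle, and $\Lambda:=\End(\cV)$ is an NCCR by (F2). By Serre vanishing, we may choose $m$ so that
\[
\Ext^i_{\X_\ell}(\cV,U\otimes\cO)=0\qquad\text{for all }i>0.
\]
By \eqref{eq:hom}, the equivalence $\RHom(\cV,-)\colon\Db(\coh\X_\ell)\simto\Db(\fmod\Lambda)$ then sends $U\otimes\cO$ to the module
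\[
T=M(\Hom(U_0\otimes L^{-m},U)).
\]

If $M(U)$ is modifying, Theorem \ref{thm:linear}\,(1) shows that $T$ has no higher self-extensions. This proves (1). If $M(U)$ gives an NCCR, then $T$ is tilting by Theorem \ref{thm:linear}\,(2), so $U\otimes\cO$ also generates $\Db(\coh\X_\ell)$. This proves that (a) implies (c). Clearly (c) implies (b), and (b) implies (a) by (F2) and \eqref{eq:hom}.
\end{proof}

For a representation $U$, let $\mathcal W(U)$ be the thick subcategory of $\Db(\coh[X/G])$ generated by $U\otimes\cO_X$. This generator has no higher self-extensions on $[X/G]$. By \eqref{eq:hom}, restriction from $\mathcal W(U)$ to $\X_\ell$ is therefore an equivalence exactly when $U\otimes\cO$ is tilting on $\X_\ell$. So Theorem \ref{thm:git} can be restated in terms of windows.

\begin{cor}
If the restriction functor $\mathcal W(U)\to\Db(\coh\X_\ell)$ is an equivalence for one generic $\ell$, then it is an equivalence for every generic $\ell$.
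\end{cor}

We close with the simplest family of windows that are not magic. It is a special case of the NCCRs studied in \cite{SVdB22,Tom}.

\begin{exa}\label{exa:nonmagic}
Let $G=\mathbb G_m$ act with weights $2,3,-2,-3$, each of multiplicity $n\geq1$, and put $\eta:=5n$. The magic windows are given by intervals of $\eta$ consecutive weights. Let $U$ have the weights
\[
\{0\}\cup\{2,3,\dots,\eta-1\}\cup\{\eta+1\}.
\]
Consider the quotient stack on which the coordinates of positive degree do not all vanish. There $\cO(k)$ has higher cohomology exactly when $-k-\eta$ lies in the semigroup $\{0,2,3,4,\dots\}$. Differences of weights of $U$ have absolute value at most $\eta+1$, and none of them equals $\pm\eta$. Hence $U\otimes\cO$ has no higher self-extensions.

The Koszul complex of the coordinates of positive degree, suitably twisted, is an exact sequence from $\cO(1)$ to $\cO(\eta+1)$. Its other terms are sums of $\cO(3),\dots,\cO(\eta-1)$. Thus $U\otimes\cO$ generates $\cO(0),\dots,\cO(\eta-1)$, and so it is a tilting bundle. Consequently $M(U)$ gives an NCCR that does not come from a magic window.
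\end{exa}

\end{document}
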